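\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\inte}{int}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}

\title{Virtual contractions and exotic $\SO_0(d,1)$ quotients\\ in every dimension.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A closed hyperbolic $d$--manifold with cubulated fundamental group has covers with $O(n^d)$ sheets that admit $\frac1n$--Lipschitz maps of nonzero degree onto any given closed, oriented Riemannian $d$--manifold. The exponent is optimal, and we determine which degrees can be guaranteed. This gives exotic quotients of $\SO_0(d,1)$ for every $d$, and proves the conjecture of Kotschick and L\"oh that every closed, oriented manifold is dominated by a hyperbolic one.
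\end{abstract}

\section{Introduction} \label{S:intro}

A map is a {\em strict contraction} if it is $K$--Lipschitz for some $K<1$. Holomorphic branched covers supply many strict contractions of nonzero degree between closed hyperbolic surfaces. For a discrete subgroup $\Gamma<\SO_0(d,1)$, write $M_\Gamma=\Gamma\backslash\HH^d$. Following a $3$--dimensional example of Agol, Lakeland and Leininger \cite{LL} proved that if $\Gamma,\Gamma'$ are the rotation subgroups of cocompact right-angled reflection groups, then finite covers of the orbifold $M_\Gamma$ map to $M_{\Gamma'}$ with degree $1$ and arbitrarily small Lipschitz constant. Such reflection groups exist only for $d\le4$, which leaves the following open.

\begin{question} \label{Q:main}
Are there strict contractions of nonzero degree between closed hyperbolic $d$--manifolds for $d\geq5$? If so, between which commensurability classes?
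\end{question}

We show that they exist in all dimensions, with no restriction on the commensurability class of the target. Throughout, $d\ge2$ and manifolds are connected and oriented. A group is {\em cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. Cubulated lattices in $\SO_0(d,1)$ include the groups considered in \cite{LL}, all cocompact lattices when $d\le3$ \cite{KM,BW}, and all cocompact arithmetic lattices of simplest type \cite{BHW}. The last family is nonempty for every $d$.

\begin{theorem} \label{T:lattices}
Let $\Gamma,\Gamma'<\SO_0(d,1)$ be cocompact lattices, with $\Gamma$ cubulated. There are a constant $C$, torsion-free finite index subgroups $\Gamma''\le\Gamma'$ and $\{\Gamma_n\le\Gamma\}_{n=1}^\infty$, and degree $1$, $\frac1n$--Lipschitz maps
\[ f_n\colon M_{\Gamma_n}\to M_{\Gamma''}, \qquad\text{with}\qquad [\Gamma:\Gamma_n]\le Cn^d. \]
\end{theorem}

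The bound on the index is optimal up to the constant, by comparison of volumes. It is new even for $d=3,4$; the subgroups in \cite{LL} have index exponential in $n$.

Theorem~\ref{T:lattices} is a case of a result in which the target is arbitrary. For a closed smooth $d$--manifold $N$, the degrees of maps from closed, stably parallelizable $d$--manifolds to $N$ form a subgroup of $\Z$. By the Pontryagin--Thom construction this is the image of the stable Hurewicz homomorphism in $H_d(N;\Z)$, and it is nonzero by Serre's finiteness theorem. Let $\kappa(N)$ be its positive generator. Thus $\kappa(N)=1$ if $N$ is stably parallelizable, and in particular if $d\le3$.

\begin{theorem} \label{T:main}
Let $M$ be a closed, aspherical Riemannian $d$--manifold whose fundamental group is Gromov hyperbolic and cubulated, and let $N$ be any closed Riemannian $d$--manifold.
\begin{enumerate}[(a)]
\item For every multiple $k$ of $\kappa(N)$ there is a constant $C$ such that, for every $n\ge1$, some cover of $M$ with at most $Cn^d$ sheets admits a $\frac1n$--Lipschitz map of degree $k$ to $N$.
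\item Any cover admitting such a map has at least $|k|n^d\Vol(N)/\Vol(M)$ sheets.
\item If $M$ is stably parallelizable, then the degree of every map from a finite cover of $M$ to $N$ is a multiple of $\kappa(N)$.
\end{enumerate}
\end{theorem}

The content is in (a); the other two parts record that it is sharp. Every closed hyperbolic manifold has a stably parallelizable finite cover \cite{Sullivan,Okun}. So for hyperbolic $M$ as in the theorem, the multiples of $\kappa(N)$ are exactly the degrees that can be obtained above every finite cover of $M$. For example, if $N$ is not spin, then $\mathrm{Sq}^2\colon H^{d-2}(N;\Z/2)\to H^d(N;\Z/2)$ is nonzero, and hence $\kappa(N)$ is even. Non-spin closed hyperbolic manifolds exist for every $d\ge4$ \cite{MRS}, so in these dimensions one cannot always take $\Gamma''=\Gamma'$ in Theorem~\ref{T:lattices}, even for torsion-free $\Gamma'$. In this respect the degree $1$ maps of \cite{LL}, which are maps of orbifolds with torsion in the domain, are special to their setting.

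Lakeland and Leininger also found strict contractions whose optimal Lipschitz constants tend to $1$, by varying both domain and target. We can keep the target fixed and prescribe the limit. Here $\ell$ denotes translation length.

\begin{theorem} \label{T:prescribed}
Let $M,N$ be closed hyperbolic $d$--manifolds, with $\pi_1M$ cubulated, and let $0<\lambda\le1$. There are finite covers $M_n$ of $M$, $K_n$--Lipschitz maps $f_n\colon M_n\to N$ of degree $\kappa(N)$ with $K_n<\lambda$, and elements $\gamma_n\in\pi_1M_n$ such that $\ell(f_{n*}(\gamma_n))/\ell(\gamma_n)\to\lambda$.
\end{theorem}

For $d=3$ and hyperbolic $M$, Theorem~\ref{T:main}(a) without the bound on the number of sheets is due to Liu and Sun \cite{LiuSun}, who improved a theorem of Sun \cite{Sun}. Gaifullin \cite{Gai} found, in each dimension, manifolds whose finite covers map with nonzero degree onto every closed manifold. His examples are hyperbolic only when $d\le4$. Theorem~\ref{T:main} shows that arithmetic manifolds of simplest type have this property for all $d$.

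\begin{corollary} \label{C:KL}
Every closed, oriented smooth manifold of dimension $d\geq 2$ admits a map of nonzero degree from a closed hyperbolic $d$--manifold.
\end{corollary}

This was conjectured by Kotschick and L\"oh \cite{KL}. It was known for $d=3$ by Brooks \cite{Brooks} and for $d=4$ by Gaifullin \cite{Gai}.

We do not know how to remove the cubulation hypothesis, so Question~\ref{Q:main} remains open for some domains. Taking $N$ to be the connected sum of two copies of $S^1\times S^{d-1}$ shows that removing it would make every cocompact lattice in $\SO_0(d,1)$ virtually surject onto a nonabelian free group. As far as we know, that is an open problem.

\subsection{Strictly dominating representations}

Let $j\colon\Gamma\to\SO_0(d,1)$ be the inclusion of a torsion-free, cocompact lattice. A representation $\rho\colon\Gamma\to\SO_0(d,1)$ is {\em strictly dominated} by $j$ if some $(j,\rho)$--equivariant map $\HH^d\to\HH^d$ is a strict contraction. In that case, Gu\'eritaud and Kassel \cite{GK} proved that the action $\gamma\cdot x=j(\gamma)x\rho(\gamma)^{-1}$ on $\SO_0(d,1)$ is properly discontinuous. Tholozan \cite{Tholozan} proved that the volume of the quotient is locally constant in $\rho$, and is given by
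\begin{equation} \label{E:volume}
\Vol(j\times\rho)={\bf V}_d\left(\Vol(M_\Gamma)+(-1)^d\Vol(\rho)\right).
\end{equation}
Here ${\bf V}_d$ is the volume of $\SO(d)$, and $\Vol(\rho)$ is the volume of the representation. If $\rho$ is induced by a map $f\colon M_\Gamma\to N$ to a closed hyperbolic manifold, then $\Vol(\rho)=\deg(f)\Vol(N)$.

Tholozan asked whether a strictly dominated representation can have nonzero volume when $d\ge3$. The resulting quotients are called {\em exotic} in \cite{LL}, where they are constructed for $d=3,4$. They exist for all $d$.

\begin{corollary} \label{C:volumes}
Let $\Gamma<\SO_0(d,1)$ be a cubulated cocompact lattice. There is $V>0$ such that, for every $m\geq 1$, some torsion-free finite index subgroup of $\Gamma$ has strictly dominated representations $\rho_k$, $|k|\le m$, with $\Vol(\rho_k)=kV$. The corresponding compact quotients of $\SO_0(d,1)$ have pairwise distinct volumes.
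\end{corollary}

Theorem~\ref{T:cusped} below extends Theorem~\ref{T:main}(a) to cusped manifolds, including all arithmetic ones.

\medskip

\noindent {\bf Plan of the paper.} The maps are compositions passing through covers of a single manifold $R$ associated to a right-angled Coxeter group. Section~\ref{S:blocks} introduces $R$ and the two maps we build with. In Section~\ref{S:construction} we first map a finite cover of $M$ to $R$ with degree $1$. As in \cite{Gai,LL}, we start from a large convex set whose faces look small from its center. We cannot reflect in these faces, and the main new step (Proposition~\ref{P:reflect}) replaces each reflection by a retraction of Haglund and Wise \cite{HW}. We then map covers of $R$ to $N$, by pulling back an immersion of the punctured target along a map from $R$ to the torus. That pullback is modeled on hyperbolization \cite{CD} (see \cite{BRR} for the case of flat complexes). The idea of embedding a complex shaped like the target in a finite cover, and collapsing its complement, comes from \cite{Sun,LiuSun}. Section~\ref{S:cusped} treats cusped manifolds.

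\section{Retractions and a map to the torus} \label{S:blocks}

\subsection{Right-angled complexes}

For a finite simplicial complex $L$ with vertex set $S$, let
\[ R_L=\{x\in[-1,1]^S \mid \{s : |x_s|<1\} \text{ is empty or a simplex of } L\}. \]
This is a connected cube complex in which every vertex link is $L$. We label each edge by the coordinate that varies along it. Let $P_L=R_L\cap[0,1]^S$, and let $\partial P_L$ be the set of points of $P_L$ with some coordinate equal to $0$. Then $P_L$ is a cone with base $\partial P_L\cong L$ and apex $(1,\ldots,1)$, and $P_L-\partial P_L$ is open in $R_L$. If $L$ is a PL $(d-1)$--sphere, then $R_L$ is a closed, orientable PL $d$--manifold, and changing the sign of one coordinate reverses its orientation. See \cite{Davis}.

A combinatorial map of cube complexes is a {\em local isometry} if it is locally injective and if edges at a vertex span a cube whenever their images do. A {\em labeled complex} is a compact cube complex with a local isometry to $R_L$, for some flag complex $L$. Its edges inherit labels. The edges at a vertex have distinct labels, and they span a cube exactly when their labels are pairwise adjacent in $L$. A compact complex with a local isometry to a labeled complex is labeled by pulling back.

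\begin{theorem}[Agol \cite{Agol}, Haglund--Wise \cite{HW}] \label{T:special}
A cubulated Gromov hyperbolic group has a finite index subgroup which is the fundamental group of a labeled complex.
\end{theorem}

Indeed, by those papers a finite index subgroup embeds in a right-angled Coxeter group and acts cocompactly on a convex subcomplex of its Davis complex. One intersects with the commutator subgroup, whose quotient of the Davis complex is $R_L$.

\subsection{Canonical retractions}

For a vertex $y$ of a labeled complex $Y$ and a label $s$, let $s\cdot y$ be the other end of the edge labeled $s$ at $y$. If there is no such edge, set $s\cdot y=y$. The next lemma is the canonical completion and retraction of \cite{HW}, which goes back to Scott \cite{Scott}. We need its explicit form.

\begin{lemma} \label{L:completion}
Let $p\colon Y\to X$ be a local isometry of labeled complexes. There is a possibly disconnected cover $X^Y\to X$ with $|Y^0|$ sheets and vertex set $Y^0\times X^0$, with the following properties.
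\begin{enumerate}
\item The edge of $X$ labeled $s$ at $x$ lifts to an edge from $(y,x)$ to $(s\cdot y,s\cdot x)$.
\item The map $y\mapsto(y,p(y))$ extends to an embedding of $Y$ as a subcomplex, lifting $p$.
\item The map $(y,x)\mapsto y$ extends to a retraction $r\colon X^Y\to Y$. It takes a cube at $(y,x)$ onto a cube at $y$ whose labels are among those of the original cube.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s,t$ be adjacent labels, and suppose $s$ occurs at $y$. Then $t$ occurs at $y$ if and only if it occurs at $s\cdot y$, since in either case there is a square. It follows that the involutions $s$ and $t$ of $Y^0$ commute.

So for a cube $Q$ of $X$ with label set $\tau$, the group $(\Z/2)^\tau$ acts on $Y^0$, as well as simply transitively on the vertices of $Q$. For a vertex $x$ of $Q$ and $y\in Y^0$, attach a copy of $Q$ with its vertex $w\cdot x$ at $(w\cdot y,w\cdot x)$, for $w\in(\Z/2)^\tau$. This is compatible with passing to faces, and defines a cover satisfying (1) and (2). The labels in $\tau$ that occur at $y$ are the same at each $w\cdot y$, and they span a cube of $Y$. Let $r$ be the coordinate projection onto that cube.
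\end{proof}

\subsection{A map to the torus} \label{S:torus}

Let $I=\{1,\ldots,d\}$. Let $\Sigma$ be the flag complex whose vertices are the elements $i\in I$ and the proper subsets $T\subsetneq I$, including $\emptyset$. Any two elements of $I$ are adjacent, $i$ is adjacent to $T$ when $i\in T$, and two subsets are adjacent when they are nested. This is a PL $(d-1)$--sphere. It arises from the boundary of the simplex on $I\cup\{\infty\}$ by stellar subdivision of the faces $T\cup\{\infty\}$, in order of decreasing dimension, with $\infty$ renamed $\emptyset$. (It is dual to the stellohedron, which also appears in \cite{Gai2}.) From now on, $R=R_\Sigma$.

Tile $\R^d$ by cubes of side $2$ with vertices in $2\Z^d$. A {\em grid face} is a closed face, of any dimension, of this tiling. Define $\theta\colon R\to\R^d/2\Z^d$ by
\[ u_i(x)=\max_{T\not\ni i}\frac{1-x_T}2, \qquad
\theta_i(x)=\begin{cases} u_i(x) & \text{if } x_i\ge0,\\ -u_i(x) & \text{if } x_i<0.\end{cases} \]

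\begin{lemma} \label{L:torus}
The map $\theta$ is Lipschitz. Let $Q$ be a cube of $R$ and $\widetilde\theta\colon Q\to\R^d$ a lift of $\theta|_Q$.
\begin{enumerate}
\item There is a grid face $F(Q)$ whose relative interior contains $\widetilde\theta(\inte Q)$.
\item If $\dim Q>0$ and $x$ is a vertex of $Q$, then $F(e)=F(Q)$ for some edge $e$ of $Q$ at $x$, where both are defined using $\widetilde\theta$.
\item Some point $w$ of the torus, with no coordinate equal to $0$, has exactly one preimage under $\theta$, and $\theta$ is a local homeomorphism there.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $i$. If $x_T\equiv1$ on $Q$ for all $T\not\ni i$, then $\theta_i\equiv0$ on $Q$. If $x_T\equiv-1$ on $Q$ for some $T\not\ni i$, then $\theta_i\equiv1$ modulo $2$. Otherwise, some $T\not\ni i$ is a label of $Q$. Then $i$ is not a label of $Q$, so $x_i$ is constant on $Q$, and $0<u_i<1$ on $\inte Q$. This proves (1), and shows that $\theta$ is Lipschitz.

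It also shows that the set of coordinates that are constant on $F(Q)$ is
\[ I(Q)=I\cap\bigcap\{T \mid x_T\not\equiv1 \text{ on } Q\}. \]
The subsets $T$ that are labels of $Q$ are nested. Let $e$ be the edge at $x$ labeled by the smallest of them, or any edge of $Q$ at $x$ if there are none. Then $I(e)=I(Q)$. Since $F(e)\subset F(Q)$, we get (2).

For (3), take $1>w_1>\cdots>w_d>0$ and suppose $\theta(x)=w$. Then $u_i(x)=w_i$ and $x_i\geq 0$ for all $i$. No $x_T$ equals $-1$, so the sets $T$ with $x_T\ne1$ form a chain $T_1\subsetneq\cdots\subsetneq T_k$. As a function of $i$, the number $u_i(x)$ vanishes on $T_1$, is constant on each of $T_2-T_1,\ldots,I-T_k$, and is nondecreasing along this list. The $w_i$ are distinct and positive, so $k=d$, the set $T_l$ consists of the largest $l-1$ elements of $I$, and $(1-x_{T_l})/2=w_{d-l+1}$. No $i$ is adjacent to $T_1=\emptyset$, so $x_i=1$ for all $i$. These conditions determine a unique point, which does map to $w$. It lies in the interior of a $d$--cube, and $\theta$ is an affine isomorphism near it.
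\end{proof}

\section{Right-angled construction} \label{S:construction}

\subsection{Reflecting in faces}

Let $p\colon Y\to X$ be a local isometry of connected labeled complexes. An {\em exit} of $Y$ is a pair $(y,s)$, where $y$ is a vertex and $s$ is a label that occurs at $p(y)$ but not at $y$. If $(y,s)$ is an exit and $t$ is adjacent to $s$, then $(t\cdot y,s)$ is also an exit. A {\em coloring} assigns a positive integer to each exit, in such a way that $(y,s)$ and $(t\cdot y,s)$ always have the same color.

Given a coloring, the {\em face} $\partial_iY$ is the union of the cubes $Q$ of $Y$ (vertices included) for which there is an exit $(y,s)$ of color $i$, with $y\in Q$ and $s$ adjacent to every label of $Q$.

\begin{proposition} \label{P:reflect}
Let $J$ be a simplicial complex with vertex set $\{1,\ldots,m\}$, and suppose that $Y$ has a coloring with colors $1,\ldots,m$. Let $\Phi\colon Y\to P_J$ be a continuous map whose $i$th coordinate vanishes on $\partial_iY$, for each $i$. Then $p$ lifts to an embedding of $Y$ in a connected finite cover $X'$ of $X$, and $\Phi$ extends to a continuous map $\Phi'\colon X'\to R_J$ such that
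\[ (\Phi')^{-1}(P_J-\partial P_J)\subset Y. \]
\end{proposition}

\begin{proof}
We eliminate the colors one at a time. We construct connected compact complexes $Y=Y_0\subset Y_1\subset\cdots\subset Y_m$, local isometries $Y_j\to X$ extending $p$, and maps $\Phi_j\colon Y_j\to R_J$ extending $\Phi$, together with a coloring of $Y_j$ using only the colors $j+1,\ldots,m$, such that:
\begin{enumerate}[(i)]
\item for $i>j$, the $i$th coordinate of $\Phi_j$ is nonnegative and vanishes on $\partial_iY_j$;
\item at each point of $Y_j-Y$, some coordinate of $\Phi_j$ is at most $0$.
\end{enumerate}
Then $Y_m$ has no exits, so it covers $X$, and we can take $X'=Y_m$ and $\Phi'=\Phi_m$.

Given $Y_j$, form the cover $X^{Y_j}\supset Y_j$ and the retraction $r$ of Lemma~\ref{L:completion}. If $(y,s)$ is an exit of $Y_j$, give its color to every edge labeled $s$ at a vertex of the form $(y,x)$. Leave the other edges uncolored. This is well defined, since $s\cdot y=y$ for an exit. By the definition of a coloring, opposite edges of a square have the same color or are both uncolored. The edges of $Y_j$ are uncolored.

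Delete all cubes having an edge of color greater than $j+1$, and let $Y_{j+1}$ be the component of what remains that contains $Y_j$. Since colors agree on parallel edges, $Y_{j+1}\to X$ is a local isometry. Its exits correspond to the deleted edges at its vertices, and the colors of these edges define a coloring of $Y_{j+1}$. Let $\eta\colon R_J\to R_J$ change the sign of coordinate $j+1$, and set
\[ \Phi_{j+1}=\begin{cases} \Phi_j & \text{on } Y_j,\\ \eta\circ\Phi_j\circ r & \text{on } Y_{j+1}-Y_j.\end{cases} \]

To check continuity, let $Q$ be a cube of $Y_{j+1}$ not contained in $Y_j$, let $Q'\subset Y_j$ be a face of $Q$, and let $y$ be a vertex of $Q'$. Since $Y_j\to X$ is a local isometry, some edge of $Q$ at $y$ does not lie in $Y_j$. Its label $s$ is adjacent to all labels of $Q'$, and $(y,s)$ is an exit of $Y_j$. The edge was not deleted, so its color is $j+1$. Hence $Q'\subset\partial_{j+1}Y_j$, and by (i) the two formulas agree on $Q'$.

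For $i>j+1$, the $i$th coordinate of $\Phi_{j+1}$ is that of $\Phi_j\circ r$. An exit $((y,x),s)$ of $Y_{j+1}$ of color $i$ comes from an exit $(y,s)$ of $Y_j$ of color $i$, so Lemma~\ref{L:completion}(3) gives $r(\partial_iY_{j+1})\subset\partial_iY_j$. This proves (i). On $Y_{j+1}-Y_j$, coordinate $j+1$ of $\Phi_{j+1}$ is at most $0$, which proves (ii).
\end{proof}

\subsection{Convex hulls}

With Section~\ref{S:cusped} in mind, we allow singular domains. By a {\em closed $d$--pseudomanifold} we mean a finite, connected, $d$--dimensional simplicial complex whose $d$--simplices are oriented so that their sum is a cycle. Degrees are defined using this cycle. A degree $1$ map from such a complex to a closed manifold is surjective on fundamental groups, since it cannot lift to a proper cover.

\begin{theorem} \label{T:to R}
Let $A$ be an aspherical closed $d$--pseudomanifold whose fundamental group is Gromov hyperbolic and cubulated. For any PL $(d-1)$--sphere $J$, some finite cover of $A$ admits a degree $1$ map to $R_J$.
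\end{theorem}

\begin{proof}
By Theorem~\ref{T:special}, after passing to a finite cover there is a homotopy equivalence $h\colon A\to X$, with $X$ a labeled complex. Let $g$ be a homotopy inverse. Choose lifts $\widetilde h,\widetilde g$ to the universal covers so that $\widetilde g\circ\widetilde h$ is properly homotopic to the identity. The space $\widetilde X$ is CAT(0), and its triangles are $\delta$--slim for some $\delta$. Write $P=P_J$.

Let $D\subset\widetilde A$ be a closed PL $d$--ball in the interior of a $d$--simplex. As $\widetilde A$ and $D$ are contractible, the pair $(\widetilde A-\inte D,\partial D)$ has trivial cohomology with all constant coefficients. By obstruction theory, $\widetilde A-\inte D$ retracts onto $\partial D$. Identifying $(D,\partial D)$ with $(P,\partial P)$, we obtain a map $u\colon\widetilde A\to P$ that is a homeomorphism on $D$ and sends the complement of $D$ into $\partial P$.

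Fix $o\in\widetilde X$, and choose $a>0$ so that $u\circ\widetilde g$ sends the complement of the open ball $B_a(o)$ into $\partial P$. Let $\pi$ be the closest point projection to the closed ball $\overline B_a(o)$. Define $\psi\colon P\to P$ by $\psi(x)_i=\max\{0,2x_i-1\}$. The straight line homotopy from $\psi$ to the identity preserves $P$ and $\partial P$. Set
\[ \Phi=\psi\circ u\circ\widetilde g\circ\pi\colon\widetilde X\to P. \]

\noindent {\bf Claim.} There is $b>a$ such that, on any convex set disjoint from $\overline B_b(o)$, some coordinate of $\Phi$ vanishes identically.

\smallskip

Let $b'=b-\delta-1>a$, and let $x,y$ be points of such a convex set. Let $x'\in[o,x]$ and $y'\in[o,y]$ be at distance $b'$ from $o$. The point $x'$ is more than $\delta$ from $[x,y]$, so it is within $\delta$ of $[o,y]$, and therefore $d(x',y')\le2\delta$. Convexity of the metric gives $d(\pi(x),\pi(y))\le2\delta a/b'$. The map $u\circ\widetilde g$ is uniformly continuous on $\overline B_a(o)$. So if $b$ is large, each coordinate of $u\circ\widetilde g\circ\pi$ varies by at most $\frac12$ on the convex set. Some coordinate vanishes at $x$, and the same coordinate of $\Phi$ then vanishes on the whole set. This proves the claim.

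Let $Y\subset\widetilde X$ be the smallest convex subcomplex containing all cubes that meet $\overline B_b(o)$. It is finite, and $Y\to X$ is a local isometry. An exit of $Y$ corresponds to an edge of $\widetilde X$ leaving $Y$, and by convexity the dual hyperplane $H$ is disjoint from $Y$. Let $Y_H$ be the intersection of $Y$ with the union of the cubes crossed by $H$. It is convex. It misses $\overline B_b(o)$, because each of its points lies in a cube not contained in $Y$. By the claim, some coordinate $i$ of $\Phi$ vanishes on $Y_H$, and we give the color $i$ to all exits dual to $H$. This is a coloring, and $\partial_iY$ lies in the union of the sets $Y_H$ of color $i$. So Proposition~\ref{P:reflect} applies to $\Phi|_Y$, and yields $\Phi'\colon X'\to R_J$.

Write $X'=G\backslash\widetilde X$, where the projection restricts to the given embedding of $Y$. Let $A'=G\backslash\widetilde A$, let $h'\colon A'\to X'$ be induced by $\widetilde h$, and set $f=\Phi'\circ h'$. We compute $\deg f$ over the open set $O=P-\partial P$. We have $\Phi^{-1}(O)\subset B_a(o)\subset Y$, the $G$--translates of $Y$ are disjoint, and $(\Phi')^{-1}(O)\subset Y$. Hence the projection $\widetilde A\to A'$ takes $(\Phi\circ\widetilde h)^{-1}(O)$ homeomorphically onto $f^{-1}(O)$, and identifies the two maps. So $\deg f$ is the degree of $\Phi\circ\widetilde h$ over $O$.

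Now homotope $\psi$, $\pi$ and $\widetilde g\circ\widetilde h$ to the identity in turn, moving $\pi$ along geodesics through $o$. This deforms $\Phi\circ\widetilde h$ to $u$ through maps sending the complement of a fixed compact set into $\partial P$. Therefore $\deg f=\pm1$. If necessary, compose with the sign change of one coordinate.
\end{proof}

\subsection{The construction}

We return to the manifold $R$ of \S\ref{S:torus}. Cube complexes carry their path metrics.

\begin{theorem} \label{T:from R}
For every closed, stably parallelizable Riemannian $d$--manifold $N$ there is a constant $C$ such that, for every $n\ge1$, some connected cover $R_n\to R$ with at most $Cn^d$ sheets admits a degree $1$, $\frac Cn$--Lipschitz map to $N$.
\end{theorem}

\begin{proof}
It suffices to treat large $n$. All implied constants below are independent of $n$.

Choose concentric closed coordinate balls $B\subset\inte B^+$ in $N$, with center $q$. Choose a smooth map $\chi\colon N\to N$ with $\chi(B)=\{q\}$ and $\chi(B^+)\subset B^+$, which is the identity outside $B^+$. The open manifold $N^\circ=N-\{q\}$ is stably parallelizable and has the homotopy type of a $(d-1)$--complex, so it is parallelizable. By Hirsch's theorem \cite{Hirsch} there is an immersion $\iota\colon N^\circ\to\R^d$. Set $\iota_n=n\iota$.

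Let $N_1=N-\inte B$, and let $N_2\subset N^\circ$ be a compact neighborhood of $N_1$. For large $n$, each $y\in N_1$ has a neighborhood in $N_2$ which $\iota_n$ maps diffeomorphically onto the ball of radius $3\sqrt d$ about $\iota_n(y)$. Call the image of a continuous section of $\iota_n$ over a grid face a {\em cell}. Two sections over a connected set that agree at one point are equal, so distinct cells have disjoint relative interiors. Let $Y$ be the complex formed by the $d$--dimensional cells that meet $N_1$, and their faces. It is contained in $N_2$ and contains a neighborhood of $N_1$. The volume of $N_2$ in the flat metric pulled back by $\iota_n$ is $O(n^d)$, so $Y$ has $O(n^d)$ cells. Define
\[ Z=\{(x,y)\in R\times Y \mid \theta(x)=\iota_n(y) \bmod 2\Z^d\}, \]
and let $p\colon Z\to R$ be the projection.

\smallskip
\noindent {\bf Claim.} $Z$ is a compact cube complex with $O(n^d)$ vertices, and $p$ is a local isometry.

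\smallskip

The map $p$ is locally injective because $\iota_n$ is. Let $(x,y)\in Z$, let $Q$ be a cube containing $x$, and lift $\theta|_Q$ so that $\widetilde\theta(x)=\iota_n(y)$. We assert that
\begin{equation} \label{E:lifting}
\begin{gathered}
p \text{ has a section over } Q \text{ through } (x,y) \\
\text{if and only if } y \text{ lies in a cell of } Y \text{ over } F(Q).
\end{gathered}
\end{equation}
Such a cell gives a section, since $\widetilde\theta(Q)\subset F(Q)$. Conversely, by Lemma~\ref{L:torus}(1), the second coordinate of a section takes an interior point of $Q$ into a cell of $Y$ over $F(Q)$. That cell gives a second section which agrees with the first at one point, hence everywhere, and so the cell contains $y$.

If $x\in\inte Q$, then $\iota_n(y)$ is in the relative interior of $F(Q)$, and the conditions in \eqref{E:lifting} hold. So the sections over cubes cover $Z$, and make it a cube complex on which $p$ is combinatorial. An open cell of $Y$ injects into the torus, so it contributes at most one vertex of $Z$ over each vertex of $R$. This gives the count. Finally, suppose $x$ is a vertex of $Q$ and every edge of $Q$ at $x$ lifts to $(x,y)$. Applying \eqref{E:lifting} to the edge from Lemma~\ref{L:torus}(2), we see that $y$ lies in a cell over $F(Q)$. So $Q$ lifts, and the claim is proved.

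\smallskip

By Lemma~\ref{L:completion}, $Z$ is a subcomplex of a cover $R^Z\to R$ with $O(n^d)$ sheets. Define $f\colon R^Z\to N$ by $f(x,y)=\chi(y)$ on $Z$, and $f=q$ off $Z$. If $(x,y)\in Z$ and $y\in N_1$, then $Y$ contains a neighborhood of $y$. In that case $p$ has a section through $(x,y)$ over a neighborhood of $x$, and so $Z$ contains a neighborhood of $(x,y)$ in $R^Z$. Thus every frontier point $(x,y)$ of $Z$ has $y\in B$. It follows that $f$ is continuous, and constant on each cube not contained in $Z$.

On a cube of $Z$, the map $f$ is the composition of $\widetilde\theta$, a section of $\iota_n$ over a grid face, and $\chi$. The section has image in the compact set $N_2$ and convex domain, so its Lipschitz constant is $O(1/n)$. Hence so is that of $f$ on each component of $R^Z$.

For large $n$, some $d$--dimensional cell of $Y$ is disjoint from $B^+$. Let $y_0$ be the point of this cell lying over the point $w$ of Lemma~\ref{L:torus}(3). Then $f^{-1}(y_0)$ is a single point, at which $f$ is a local homeomorphism. On the component $R_n$ of $R^Z$ containing that point, $f$ has degree $\pm1$. If the degree is $-1$, compose the covering map with an orientation reversing isometry of $R$; this reverses the induced orientation of $R_n$.
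\end{proof}

\subsection{Proofs of Theorems~\ref{T:lattices}, \ref{T:main} and \ref{T:prescribed}} \label{S:proofs}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By the definition of $\kappa(N)$, there are a closed, stably parallelizable manifold $N'$ and a smooth map $N'\to N$ of degree $k$. Give $N'$ any metric. By Theorem~\ref{T:to R}, there are a finite cover $M'$ of $M$ and a degree $1$ map $M'\to R$, which we may take to be Lipschitz. Let $R_n\to N'$ be given by Theorem~\ref{T:from R}, and let $M_n\to M'$ be the pullback of the cover $R_n\to R$. Since $M'\to R$ is surjective on fundamental groups, $M_n$ is connected. The lifted map $M_n\to R_n$ has degree $1$, and its Lipschitz constant is bounded independently of $n$. So
\[ M_n\to R_n\to N'\to N \]
has degree $k$ and Lipschitz constant $O(1/n)$, while $M_n\to M$ has $O(n^d)$ sheets. Replacing $n$ by a fixed multiple of $n$ gives (a).

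A $\frac1n$--Lipschitz map has Jacobian at most $n^{-d}$ almost everywhere, which gives (b). Covers of a stably parallelizable manifold are stably parallelizable, which gives (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:lattices}]
By Selberg's lemma and \cite{Sullivan,Okun}, there is a torsion-free finite index subgroup $\Gamma''\le\Gamma'$ with $M_{\Gamma''}$ stably parallelizable. Apply Theorem~\ref{T:main}(a) with $k=1$ to a manifold cover of $M_\Gamma$ and to $N=M_{\Gamma''}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:volumes}]
Let $N$ be a closed, stably parallelizable hyperbolic $d$--manifold, and $V=\Vol(N)$. The connected sum $N'$ of $m$ copies of $N$ and $m$ copies of $-N$ is stably parallelizable, and has a smooth map to $N$ of each degree $k$ with $|k|\le m$. By Theorem~\ref{T:main}, a finite manifold cover of $M_\Gamma$ has a degree $1$ map to $N'$ whose Lipschitz constant is so small that all $2m+1$ compositions are strict contractions. Let $\rho_k$ be the induced representations, and apply \eqref{E:volume}.
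\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:prescribed}]
Let $N'$ be a closed, stably parallelizable manifold that maps to $N$ with degree $\kappa(N)$. Let $c\colon\R\to N$ be a unit speed closed geodesic of length $\ell_0$, and put $q=c(0)$. Apply Theorem~\ref{T:main} with $k=1$ to the target $N'\#(S^1\times S^{d-1})$, and compose with a pinching map. We get a finite cover $M'$ of $M$ and a $\frac\lambda2$--Lipschitz map $M'\to N\vee S^1$, with wedge point $q$, which has degree $\kappa(N)$ over $N$ and induces a surjection $\pi_1M'\to\pi_1S^1$.

Let $M_\infty$ be the associated infinite cyclic cover, with deck group $\langle t\rangle$. It maps properly to a line with a copy of $N$ attached at each integer. Collapsing everything except one copy of $N$, we obtain a $\frac\lambda2$--Lipschitz map $F\colon M_\infty\to N$ of degree $\kappa(N)$, equal to $q$ outside a compact set. Fix $x_0\in M_\infty$, and set
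\[ \mu=\lim_{i\to\infty}\frac{d(x_0,t^ix_0)}i>0, \qquad v(x)=\inf_{i\in\Z}\left(d(x,t^ix_0)+\mu i\right). \]
Subadditivity gives $d(x_0,t^ix_0)\ge\mu|i|$. So $v$ is finite and $1$--Lipschitz, with $v(x_0)=0$ and $v(tx)=v(x)+\mu$. In particular $v$ is proper, and its level sets have diameter at most some $D$. Choose $b>0$ so that $F=q$ wherever $|v|\ge b$.

For large $n$, let $k_n$ be the largest integer with $s_n=k_n\ell_0/(\mu n-2b)<\lambda$. Then $s_n\to\lambda$. On $M_n=\langle t^n\rangle\backslash M_\infty$, define
\[ f_n=\begin{cases} F & \text{where } -b\le v\le b,\\ c(s_n(v-b)) & \text{where } b\le v\le\mu n-b.\end{cases} \]
This map has degree $\kappa(N)$ and Lipschitz constant at most $\max\{\frac\lambda2,s_n\}<\lambda$.

Fix $i$ with $\mu i>b+D$, and a path $\alpha$ from $t^{-i}x_0$ to $t^ix_0$. Follow $\alpha$ by a shortest path from $t^ix_0$ to $t^{n-i}x_0$. This projects to a loop $\gamma_n$ in $M_n$ of length $\mu n+o(n)$. A subarc of a shortest path with both ends on one level set of $v$ has length at most $D$, so the second path stays in the region $b<v<\mu n-b$. Consequently, for large $n$, $f_{n*}(\gamma_n)$ is conjugate to $gc^{k_n}$, where $g=[F\circ\alpha]$ is independent of $n$.

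The element $g$ does not take one endpoint of the axis of $c$ to the other. If it did, discreteness would force it to reverse the axis, and it would have finite order. Therefore $\ell(gc^{k_n})=k_n\ell_0+O(1)$, and
\[ \lambda>\frac{\ell(f_{n*}(\gamma_n))}{\ell(\gamma_n)}\ge\frac{k_n\ell_0+O(1)}{\mu n+o(n)}\longrightarrow\lambda. \qedhere \]
\end{proof}

\section{Noncompact examples and Dehn filling} \label{S:cusped}

A cusped $3$--dimensional example appears in \cite{LL}. We obtain examples in all dimensions by filling the cusps first. The hypothesis is now that the lattice is virtually compact special or, more generally, virtually sparse special in the sense of Wise \cite{Wise}. This holds for all noncocompact lattices when $d=3$ \cite{Wise}, and for all noncocompact arithmetic lattices \cite{BHW,BW} (see \cite[Theorem 7.4]{PS}).

\begin{theorem} \label{T:cusped}
Let $d\ge3$, and let $M=M_\Gamma$ be a noncompact, finite volume hyperbolic $d$--manifold with $\Gamma$ virtually sparse special. Then Theorem~\ref{T:main}(a) holds for $M$, with maps that are locally constant outside a compact set.
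\end{theorem}

The degree of such a map $f$ is $\int f^*d\mathrm{vol}_N/\Vol(N)$. When $N$ is hyperbolic, $k\neq 0$ and $n\ge2$, the induced representations are strictly dominated and have nonzero volume.

Let $P_1,\ldots,P_l$ represent the conjugacy classes of cusp subgroups of $\Gamma$. We use two results on fillings.
\begin{enumerate}[(A)]
\item There are finite index subgroups $\dot P_i\le P_i$ with the following property. If each $\Lambda_i\le\dot P_i$ is normal and of finite index in $P_i$, then $\overline\Gamma=\Gamma/\langle\!\langle\Lambda_1,\ldots,\Lambda_l\rangle\!\rangle$ is Gromov hyperbolic and virtually compact special \cite[Theorem 15.6]{Wise}; see also \cite{Einstein} for the virtually compact special case. Moreover, each $P_i/\Lambda_i$ injects into $\overline\Gamma$ provided the $\Lambda_i$ avoid a certain finite set of nontrivial elements \cite{Osin,GM}.
\item Suppose that all cusps of a finite volume hyperbolic manifold have disjoint neighborhoods bounded by flat tori, on which every closed geodesic is longer than $2\pi$. Replacing each neighborhood by the cone on its boundary gives a locally CAT(0), hence aspherical, space. This is due to Mosher and Sageev; see \cite[Theorem 2.7]{FM}.
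\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{T:cusped}]
Fix disjoint horospherical cusp neighborhoods in $M$. Let $\Lambda_i$ be the group of $m$th powers of translations in $P_i$. For $m$ sufficiently divisible, both conclusions of (A) hold, and every nontrivial element of $\Lambda_i$ translates the chosen horosphere by more than $2\pi$.

Let $\overline\Gamma_1\le\overline\Gamma$ be a torsion-free subgroup of finite index, and let $\Gamma_1\le\Gamma$ be its preimage. The finite groups $P_i/\Lambda_i$ and their conjugates meet $\overline\Gamma_1$ trivially. So the cusp subgroups of $\Gamma_1$ are exactly the $\Gamma$--conjugates of the $\Lambda_i$, and they generate the kernel of $\Gamma_1\to\overline\Gamma_1$. Coning off the cusps of $M_{\Gamma_1}$ therefore gives a closed pseudomanifold $A$ with $\pi_1A=\overline\Gamma_1$. It is aspherical by (B), and its fundamental group is Gromov hyperbolic and cubulated.

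By Theorem~\ref{T:to R}, a finite cover $A'$ of $A$ has a degree $1$ map to $R$. Let $M_{\Gamma_1}\to A$ be the map collapsing a smaller neighborhood of each cusp to the corresponding cone point. It is surjective on fundamental groups, so $A'$ pulls back to a connected finite cover $M'$ of $M_{\Gamma_1}$. The composition $M'\to A'\to R$ has degree $1$, is surjective on fundamental groups, and is locally constant outside a compact set. We may take it to be Lipschitz. With this map, the proof of Theorem~\ref{T:main}(a) in \S\ref{S:proofs} applies unchanged.
\end{proof}

\end{document}
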